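# Cubic relations and Hilbert series of Nichols algebras of group type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, over any field, the Nichols algebras with many cubic relations of absolutely irreducible Yetter–Drinfeld modules whose support generates a nonabelian group. Earlier classifications needed an assumption on the Hurwitz orbits of the support. We also prove that the Hilbert series of every finite-dimensional Nichols algebra of group type is a product of cyclotomic polynomials.

## 1. Introduction

The classification of finite-dimensional pointed Hopf algebras requires knowing which Yetter–Drinfeld modules $V$ over a group $G$ have a finite-dimensional Nichols algebra $\mathfrak B(V)$. The main open case is that of *elementary* modules: $V$ is finite-dimensional and absolutely irreducible, and its support generates the nonabelian group $G$. In characteristic zero, solvable groups are treated in [AHV] and the transpositions of $\mathbb S_n$, $n\ge6$, in [A+]. The known finite-dimensional examples are those of Table 1, see [GVV].

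The Hilbert series of all these examples factor into polynomials $(n)_{t^k}$, where $(n)_t=1+t+\dots+t^{n-1}$. To discuss this, let $D=\dim V$ and define integers $\varepsilon_n$ by
$$\mathcal H_{\mathfrak B(V)}(t)=\prod_{n\ge1}(1-t^n)^{\varepsilon_n}.$$
Then
$$\varepsilon_2=\frac{D(D+1)}2-\dim\mathfrak B_2(V),\qquad \varepsilon_3=D\dim \mathfrak B_2(V)-\dim\mathfrak B_3(V)-\frac{D^3-D}3 .$$

Graña, Heckenberger and Vendramin [GHV] classified the elementary modules with $\varepsilon_2\ge0$. Equivalently, the Hilbert series is a product of factors $(n)_t$. Heckenberger, Lochmann and Vendramin then studied the condition $\varepsilon_3\geq 0$, which admits two more examples. They settled it for braided racks [HLV1], and later for racks such that the first braid generator has only cycles of length at most four on the Hurwitz orbits modulo the center [HLV2]. The second paper uses the computer classification of indecomposable racks of size at most $35$, and reduces the general case to a conjecture on cellular automata. Special cases of that conjecture are proved in [Re]. Lentner and Lochmann [LL] observed that in the known examples the graded traces of group elements also have only roots of unity as zeros.

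This paper has two main results.

- Theorem 4.5 classifies the elementary modules with $\varepsilon_3\ge0$, with no assumption on the rack or the field. They are exactly those of Table 1. The proof rests on Theorem 4.3, an upper bound for $\varepsilon_3$ which is attained for every rack in the table.
- Theorem 5.4 shows that every finite-dimensional Nichols algebra of group type has Hilbert series $\prod_{n\ge2}(n)_t^{\varepsilon_n}$, with finitely many nonzero, possibly negative, exponents. It also proves the observation on graded traces for all finite groups over $\mathbb C$.

We do not prove that Table 1 contains all finite-dimensional examples, as conjectured in [HLV2, Conjecture 1.1]. By our results, that conjecture is equivalent to the statement that $(3)_t$ never occurs in the denominator when $V$ is elementary. The conjecture on cellular automata is avoided, not proved.

Plagues, the passage to the modular group, and the idea of weighting triples come from [HLV1, HLV2]. The new step is to regard cubic relations as cocycles of the braid group and to bound them by counting generators of a stabilizer. This count imitates the one for Seifert manifolds [BZ], and needs no computer. Other links between Nichols algebras and braid group cohomology are in [ETW, KS]. The second result uses a twisted form of Igusa's formula for the graded Cartan determinant [Ig].

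**Table 1.** Racks and their elements $x_i$ are named as in [GHV]. The module is induced from the given character of the centralizer of $x_1$, and $\zeta^2+\zeta+1=0$.

| Rack | Character | Hilbert series | Characteristic |
|---|---|---|---|
| $\mathbb D_3$ | $x_1\mapsto-1$ | $(2)_t^2(3)_t$ | |
| $\mathbb D_3$ | $x_1\mapsto\zeta$ | $(3)_t(4)_t(6)_t(6)_{t^2}$ | $2$ |
| $\mathcal T$ | $x_1\mapsto-1,\ x_4x_2\mapsto1$ | $(2)_t^2(3)_t^2$ | $2$ |
| $\mathcal T$ | $x_1\mapsto-1,\ x_4x_2\mapsto1$ | $(2)_t^2(3)_t(6)_t$ | $\ne2$ |
| $\mathcal T$ | $x_1\mapsto\zeta,\ x_4x_2\mapsto-\zeta^2$ | $(6)_t^4(2)_{t^2}^2$ | |
| $\mathrm{Aff}(5,2)$, $\mathrm{Aff}(5,3)$ | $x_1\mapsto-1$ | $(4)_t^4(5)_t$ | |
| $\mathcal A$ | $x_1\mapsto-1,\ x_4\mapsto\pm1$ | $(2)_t^2(3)_t^2(4)_t^2$ | |
| $\mathcal B$ | $x_1,x_6\mapsto-1$ | $(2)_t^2(3)_t^2(4)_t^2$ | |
| $\mathrm{Aff}(7,3)$, $\mathrm{Aff}(7,5)$ | $x_1\mapsto-1$ | $(6)_t^6(7)_t$ | |
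| $\mathcal C$ | $x_1\mapsto-1,\ (x_8,x_9)\mapsto\pm(1,1)$ | $(4)_t^4(5)_t^2(6)_t^4$ | |

## 2. Racks

### 2.1. Generalities

Let $G$ be a nonabelian group generated by a finite conjugacy class $X$, and let $d=\#X$. Write $\varphi_x(y)=x\triangleright y=xyx^{-1}$.

Let $\operatorname{len}(x,y)$ be the size of the orbit of $(x,y)$ under $(x,y)\mapsto(x\triangleright y,x)$. This number is symmetric in $x,y$ and invariant under conjugation. It is $1$ if and only if $x=y$, and at most $2$ if and only if $xy=yx$ [GHV, §2.3].

Fix $x\in X$ and put
$$k_n=\#\{y\in X\mid \operatorname{len}(x,y)=n\},\qquad K=k_3+k_4+\cdots.$$
Let $m$ be the number of $y$ with $\operatorname{len}(x,y)=3$ that lie in a cycle of $\varphi_x$ of length $3$ or $5$. These numbers do not depend on $x$.

For $n\ge3$, the map $\varphi_x$ permutes the set counted by $k_n$ without fixed points, so $k_n\neq1$. In particular $K\ge2$. Moreover $m\le k_3$ and $m\in3\mathbb N_0+5\mathbb N_0$.

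**Theorem 2.1** ([GHV, §2.3]). *If $\sum_{n\ge3}\frac{n-2}{2n}k_n\le1$, then $X$ is isomorphic to one of the nine racks in Table 1. The two racks of size five have $K=k_4=4$. The other seven have $K=k_3$.*

**Proposition 2.2.** *If $K^2\le 6k_3+4k_4+m$, then $X$ is isomorphic to one of the racks in Table 1.*

*Proof.* We have $K^2\le7k_3+4k_4$. If $k_n\ne0$ for some $n\ge5$, then $k_3+k_4\le K-2$. This gives $K^2-7K+14\le0$, which is impossible. Hence $K=k_3+k_4$ and $3k_4\le K(7-K)$.

The only solutions with $k_3,k_4\ne1$ and $k_3/6+k_4/4>1$ are $(k_3,k_4)=(7,0)$, $(4,2)$ and $(2,3)$. They require $m=7$, $m=4$ and $m\in\{1,2\}$, respectively. None of these lies in $3\mathbb N_0+5\mathbb N_0$. Thus Theorem 2.1 applies. ∎

### 2.2. Hurwitz orbits

The braid group $\mathbb B_3$ acts on $X^3$ by
$$\sigma_1(x,y,z)=(x\triangleright y,x,z),\qquad\sigma_2(x,y,z)=(x,y\triangleright z,y).$$
This action preserves $xyz$ and commutes with conjugation. Put $a=\sigma_1\sigma_2$ and $b=a\sigma_1$. Then $\mathbb B_3=\langle a,b\mid a^3=b^2\rangle$ and $b\sigma_2=\sigma_1b$. The center is generated by $\Delta=a^3$, and $\mathbb B_3/\langle\Delta\rangle=\mathrm{PSL}_2(\mathbb Z)$. We have
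$$a(x,y,z)=(xy\triangleright z,x,y),\qquad b(x,y,z)=(xy\triangleright z,x\triangleright y,x).\tag{2.1}$$
The element $\Delta$ conjugates all entries by $xyz$, and $\sigma_1^2$ conjugates the first two entries by $xy$.

Let $\mathcal O\subseteq X^3$ be an orbit and $n=\#\mathcal O$. A *cycle* is an orbit of $\langle\sigma_1\rangle$ in $\mathcal O$, and $l$ is the number of cycles. All $\langle\Delta\rangle$-orbits in $\mathcal O$ have the same size $N$. The quotient $\overline{\mathcal O}=\mathcal O/\langle\Delta\rangle$ is a transitive $\mathrm{PSL}_2(\mathbb Z)$-set of size $\mu=n/N$.

A *cusp* is an orbit of $\langle\sigma_1\rangle$ in $\overline{\mathcal O}$, and its *width* is its size. Over a cusp of width $w$ lie $N/\alpha$ cycles of length $\alpha w$, for some divisor $\alpha$ of $N$. We call $\alpha$ the *multiplicity* of the cusp. Two cusps are *adjacent* if $b$ maps a point of one to a point of the other.

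The fixed points of $b$ and of $a$ in $\overline{\mathcal O}$ are the *elliptic points*, of multiplicity $2$ and $3$ respectively. Let $\nu_2,\nu_3$ be their numbers and $s\geq1$ the number of cusps. A *cone point* is a cusp or elliptic point of multiplicity greater than one. Let $r$ be the number of cone points and $A$ the least common multiple of all multiplicities.

The genus $g\ge0$ of the modular curve of $\overline{\mathcal O}$ satisfies [Sh, Proposition 1.40]
$$\mu=12(g-1)+6s+3\nu_2+4\nu_3.\tag{2.2}$$
Put $\chi=2-2g-\sum(1-1/\alpha)$, the sum running over the cone points. Since $l/N$ is the sum of $1/\alpha$ over the cusps, (2.2) gives
$$l=\frac n6+N\chi.\tag{2.3}$$

We call $\mathcal O$ *split* if it contains a triple $(x,y,z)$ such that $y$ commutes with $x$ and $z$.

**Lemma 2.3.**

1. *Every cycle has length at most $l$.*
2. *Adjacent cusps have coprime multiplicities. A cusp of width greater than $\mu/2$ is adjacent to itself, and so has multiplicity one.*
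3. *If $\mathcal O$ is not split and $N=1$, then all cycles have length at least $3$, and $r=0$.*
4. *If $p=(x,y,z)$ and $\Delta p=\sigma_1^jp$, then conjugation by $z$ acts on the cycle of $p$ as $\sigma_1^{j-2}$.*

*Proof.* A triple in $\mathcal O$ is determined by its first and last entries. Hence a cycle meets a $\langle\sigma_2\rangle$-orbit at most once, as noted in [HLV2, §4]. There are $l$ orbits of $\langle\sigma_2\rangle$, which proves (1).

Let $\alpha,\alpha'$ be the multiplicities of the cusps below $p$ and $bp$. The subgroup of order $\alpha$ of $\langle\Delta\rangle/\langle\Delta^N\rangle$ preserves $\langle\sigma_1\rangle p$, and the subgroup of order $\alpha'$ preserves $\langle\sigma_2\rangle p$. Their intersection fixes $p$, so it is trivial. This proves (2).

If $N=1$, then $y$ commutes with $xyz$ for all $(x,y,z)\in\mathcal O$. If $y$ commuted with $x$, the orbit would be split. So all cycles have length at least $3$, and by (2.1) there are no elliptic points. This proves (3).

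Claim (4) follows from $z=(xy)^{-1}(xyz)$ and the descriptions of $\Delta$ and $\sigma_1^2$. ∎

### 2.3. Generators of the stabilizer

Fix $o\in\mathcal O$ with stabilizer $\Gamma\subseteq\mathbb B_3$. Define
$$\eta=\begin{cases}-1&\text{if } g=0,\ r\le1\text{ and }A\mu=6N,\\ 2g+\max(r-2,0)&\text{otherwise.}\end{cases}$$
A *meridian* over a cusp is an element $\xi^{-1}\sigma_1^{L}\xi\in\Gamma$, where $\xi o$ lies in a cycle of length $L$ over this cusp.

**Lemma 2.4.**

1. *$N$ is prime to the multiplicity of each elliptic point.*
2. *Assume that $g=0$, and let $\alpha_1,\dots,\alpha_k$ be the multiplicities of the cusps and elliptic points. Then $\mu/(6N)=-\sum\beta_i/\alpha_i$ for some integers $\beta_i$ prime to $\alpha_i$. In particular, $6N$ divides $A\mu$.*
3. *$\Gamma$ is generated by $s$ meridians, one over each cusp, and $\eta+1$ further elements.*

*Proof.* Let $h=\Delta^N$. Then $\Gamma/\langle h\rangle$ is a point stabilizer of $\overline{\mathcal O}$. As a Fuchsian group, it has standard generators $u_1,v_1,\dots,u_g,v_g,\gamma_1,\dots,\gamma_k$ with
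$$[u_1,v_1]\cdots[u_g,v_g]\gamma_1\cdots\gamma_k=1.$$
The $\gamma_i$ belong to the cusps and elliptic points, in any prescribed order. Lift these generators to $\Gamma$.

For a cusp of width $w_i$ we have $\gamma_i=\xi_i^{-1}\sigma_1^{w_i}\xi_i\Delta^{j_i}$, where $\xi_io$ lies over the cusp and $j_i$ has order $\alpha_i$ modulo $N$. Let $m_i=\xi_i^{-1}\sigma_1^{\alpha_iw_i}\xi_i$ and $\beta_i=j_i\alpha_i/N$.

For an elliptic point, $\gamma_i$ is conjugate to $a^{\pm1}\Delta^{j_i}$ or $b^{\pm1}\Delta^{j_i}$. Hence $\gamma_i^{\alpha_i}=h^{\beta_i}$ with $N\beta_i=\pm1+\alpha_ij_i$. This proves (1). In this case put $m_i=1$ and $w_i=0$.

In both cases
$$\gamma_i^{\alpha_i}=m_ih^{\beta_i},\qquad\gcd(\alpha_i,\beta_i)=1.\tag{2.4}$$

If $g=0$, choose the lifts with $\gamma_1\cdots\gamma_k=1$. The homomorphism $\mathbb B_3\to\mathbb Z$ with $\sigma_1,\sigma_2\mapsto1$ sends $\gamma_i$ to $w_i+6N\beta_i/\alpha_i$. Since $\sum w_i=\mu$, claim (2) follows.

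The group $\Gamma$ is generated by $h$, the $u_j,v_j$, and all $\gamma_i$ but one. If there are cone points, we omit the generator of one of them. By (2.4), the abelian group $\langle\gamma_i,h\rangle$ is generated by $m_i$ and one more element, which can be taken to be $h$ if $\alpha_i=1$. So the meridians $m_i$ and $2g+\max(r-1,1)$ further elements generate $\Gamma$.

Finally let $g=0$, $r\le1$ and $A\mu=6N$. Arrange that $\alpha_k=A$. Choose $\gamma_i=m_i$ for $i<k$, and $\gamma_k=(\gamma_1\cdots\gamma_{k-1})^{-1}$. Then $\beta_i=0$ for $i<k$, so $\beta_k=-1$. Hence $h=\gamma_k^{-A}m_k$, and the $m_i$ generate $\Gamma$. ∎

### 2.4. Weights

Following [HLV1], a subset $Y\subseteq\mathcal O$ is a *plague* if it grows to $\mathcal O$ under the following rule: whenever two terms of a list $p,\sigma_2p,ap$ belong to the set, add the third.

Call $(x,y,z)\in X^3$ *special* if $\operatorname{len}(y,z)=3$, the element $y$ lies in a cycle of $\varphi_z$ of length $L\in\{3,5\}$, and $x=\varphi_z^{L-2}(y)$. There are $dm$ special triples. We count the following triples in $\mathcal O$:

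- $P$ is the number of triples whose middle entry commutes with neither of the other two.
- $f_j$ is the number of triples $(x,x,y)$ with $\operatorname{len}(x,y)=j$.
- $f_*$ is the number of special triples.

Put
$$\kappa=\frac{f_3}4+\frac{f_4}6+\frac{f_*}{24},\qquad\omega(\mathcal O)=\frac n3-\frac P{24}+\kappa.$$
The orbits of size one are the sets $\{(x,x,x)\}$. Summing over the other orbits gives
$$\sum_{\#\mathcal O>1}\omega(\mathcal O)=\frac{d^3-d}3-\frac d{24}\,(K^2-6k_3-4k_4-m).\tag{2.5}$$

**Lemma 2.5.** *Let $\mathcal O$ be split and $n>1$. Then each triple of $\mathcal O$ has an entry commuting with the other two, and $\mathcal O$ has a plague of size $n/3\le\omega(\mathcal O)$.*

*Proof.* Let $(x,y,z)\in\mathcal O$ with $y$ commuting with $x$ and $z$. If $y\in\{x,z\}$, then all entries commute and can be permuted. So we may assume that $y\notin\{x,z\}$.

Then $y$ occurs exactly once in each triple of $\mathcal O$ and commutes with the other entries. Hence $P=0$. Let $\mathcal O_i$ be the set of triples with $y$ in position $i$. The element $a$ permutes $\mathcal O_1,\mathcal O_2,\mathcal O_3$ cyclically. Start with $\mathcal O_1$. The rule for $p\in\mathcal O_1$ adds $\mathcal O_2$, and then the rule for $p\in\mathcal O_3$ adds $\mathcal O_3$. ∎

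**Theorem 2.6.** *Let $\mathcal O$ be an orbit which is not split. Then one of the following holds.*

1. *$l+\eta\le\omega(\mathcal O)$.*
2. *$\sigma_1$ has no fixed point in $\mathcal O$, and $\mathcal O$ has a plague of size at most $\omega(\mathcal O)$.*

## 3. The proof of Theorem 2.6

Let $n'$ be the number of points in cycles of length at most two. The same number of points lie in $\langle\sigma_2\rangle$-orbits of size at most two. The two sets are disjoint because $\mathcal O$ is not split. Thus $P=n-2n'$ and
$$\omega(\mathcal O)=\frac{7n}{24}+\frac{n'}{12}+\kappa.\tag{3.1}$$
By (2.3), alternative (1) is equivalent to
$$\eta+N\chi\le\frac n8+\frac{n'}{12}+\kappa.\tag{3.2}$$
A sufficient condition for (3.2) is
$$\frac\eta N+\chi\le\frac\mu8.\tag{3.3}$$

If $\chi>0$, then $g=0$ and $r\le3$. Among the orbits with $\chi>0$ and $N\ge2$, we say that $\mathcal O$ has *type I* if $(\mu,s,\nu_2,\nu_3)=(4,2,0,1)$, and *type II* if $(\mu,s,\nu_2,\nu_3)=(6,3,0,0)$.

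### 3.1. The case $\chi\le0$

By (2.3), $l\le n/6$, so some cycle has length at least $6$. Lemma 2.3(1) gives $l\ge6$, and hence $n\ge36$. It therefore suffices to show that $\eta+N\chi\le2$.

If $N=1$, then $r=0$ and $\eta+\chi=2$. If $N\ge2$, then $N\chi\le2\chi\le4-4g-r$. Hence $\eta+N\chi\le4-2g-\min(r,2)$. This is at most $2$, since $\chi\le0$ forces $g\ge1$ or $r\ge3$.

### 3.2. The case $\chi>0$ and $N=1$

By Lemma 2.3(3), $\chi=2$ and $l=n/6+2\le n/3$. So $n$ is a multiple of $6$ and $n\ge12$. Also $\eta\le0$. If $n\ge18$, then (3.3) holds.

If $n=12$, then all cycles of $\sigma_1$ and $\sigma_2$ have length $3$. By Lemma 2.3(4) with $j=0$, conjugation by $z$ acts as $\sigma_1$ on the cycle of any $(x,y,z)\in\mathcal O$. The triples of a cycle have distinct middle entries, so $(x,y,z)$ is special. Hence $\kappa=1/2$ and (3.2) holds.

### 3.3. The case $\chi>0$ and $N\ge2$, excluding types I and II

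*Step 1.* $r=0$. Then $\chi=2$, $\eta\le 0$ and $6N\mid\mu$. Either $\mu\ge18$, or $\mu=12$, $N=2$ and $\eta=-1$. In both cases (3.3) holds.

*Step 2.* $r=1$. Then $\chi\le3/2$ and $\eta\le0$, so (3.3) holds for $\mu\ge12$. By (2.2), the remaining possibilities for $(\mu,A)$ are $(3,2)$, $(10,3)$ and $(9,2)$. We use $6N\mid A\mu$.

- The first is impossible, since $N\ge2$.
- In the second, $N=5$, $\eta=-1$ and $\chi=4/3$, so (3.3) holds.
- In the third, $N=3$, $\eta=-1$ and $s=3$. Not all cusps have width $3$, since the quotient of $\mathrm{PSL}_2(\mathbb Z)$ by the relation $\sigma_1^3=1$ is $\mathbb A_4$, which has no orbit of size $9$. So some cusp has width at most $2$, and $n'\ge3$. Now (3.2) follows from $7/2\le27/8+1/4$.

*Step 3.* $r\in\{2,3\}$. If $r=2$, then $\eta=0$ and $\chi\le1$. If $r=3$, then $\eta=1$ and $\chi\le1/2$. So (3.3) holds for $\mu\ge8$. Let $\mu\le7$. By (2.2), $s\le2$, as type II is excluded.

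Suppose that $s=1$. The cusp has multiplicity one by Lemma 2.3(2). By (2.2) and $\chi>0$, the triple $(\mu,\nu_2,\nu_3)$ is one of
$$(1,1,1),\quad(2,0,2),\quad(3,3,0),\quad(4,2,1),\quad(5,1,2).$$
The corresponding values of $A\mu/6$ are $1,1,1,4,5$. By Lemma 2.4(1),(2), only the last case allows $N\ge2$. There $N=5$ and $\chi=1/6$, so (3.3) holds.

Suppose that $s=2$. Then $(\mu,\nu_2,\nu_3)$ is $(3,1,0)$, $(6,2,0)$ or $(7,1,1)$.

- If $\mu=3$, the cusp of width $2$ is adjacent to itself and has multiplicity one. Then $\mathcal O$ is split, a contradiction.
- If $\mu=6$, then $N$ is odd. The case $r=2$ would give $N\mid2$. So $r=3$, one cusp has multiplicity $\alpha\ge3$, and $\eta/N+\chi=1/N+1/\alpha\le2/3$.
- If $\mu=7$ and $r=2$, then $\eta/N+\chi=5/6$. If $\mu=7$ and $r=3$, then $N$ is prime to $6$ and $\eta/N+\chi\le1/5+1/30$.

Thus (3.3) holds in each possible case.

### 3.4. Orbits of type I

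On $\overline{\mathcal O}$, the element $a$ acts as a $3$-cycle and $b$ as a double transposition. So the cusps have widths $1$ and $3$, and the second has multiplicity one.

Choose $o$ over the first cusp. Then $\sigma_1o=\Delta^jo$ for some $j$, and $\langle\sigma_2\rangle o$ has three elements. The identity $(\sigma_1\sigma_2^3)^3=\Delta^2$ gives $3j\equiv2\pmod N$. Hence $3\nmid N$, and the first cusp has multiplicity $N/\gcd(2,N)$.

*Step 1.* $N=2$. Then $r=1$, $\eta=-1$, $\chi=4/3$ and $n'=f_3=2$. Inequality (3.2) follows from $5/3=1+1/6+1/2$.

*Step 2.* $N\ge4$. Then $\sigma_1$ has no fixed point, and we prove alternative (2). Let $F_i=\langle\Delta\rangle\sigma_2^io$ for $i=0,1,2$, and let $F_3$ be the fourth point of $\overline{\mathcal O}$.

We have $aF_2=F_0$. Also $aF_3\ne F_3$, because $F_3$ is fixed by $\sigma_2$ and not by $\sigma_1$. Hence $aF_1=F_1$ and $aF_0=F_3$. Since $a^3=\Delta$, the group $\langle a\rangle$ is transitive on $F_1$.

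Start with $F_0$ and one point of $F_1$. The rule for $p\in F_2$ adds $F_2$. The rule for $p\in F_1$ then adds $F_1$, and the rule for $p\in F_0$ adds $F_3$. So there is a plague of size $N+1$.

By (3.1), it remains to check that $N+1\le 7N/6+n'/12+\kappa$. This is clear for $N\ge6$. For $N=4$ it holds because $n'=4$. For $N=5$ we have $\Delta p=\sigma_1^{-1}p$ for all $p=(x,y,z)\in F_0$, and $F_0$ is a cycle. By Lemma 2.3(4), conjugation by $z$ acts on it as $\sigma_1^2$, so conjugation by $z^3$ acts as $\sigma_1$. The five triples of $F_0$ are therefore special, and $\kappa\ge5/24>1/6$.

### 3.5. Orbits of type II

Up to conjugacy, $\mathrm{PSL}_2(\mathbb Z)$ has two torsion-free subgroups of index $6$ and genus $0$. They correspond to the two ways of gluing two triangles into a sphere. The group $\Gamma(2)$ has three pairwise adjacent cusps of width $2$. The group $\Gamma_0(4)$ has cusps of widths $1,1,4$, and the last has multiplicity one by Lemma 2.3(2).

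Here $A\mid N$, and $N\mid A$ by Lemma 2.4(2). So $A=N$ and $r\ge1$.

*Step 1.* $r=1$. Then $\eta=-1$ and $\eta+N\chi=N$. For $\Gamma(2)$, two adjacent cusps would have multiplicity one, and $\mathcal O$ would be split. For $\Gamma_0(4)$, one cusp of width $1$ has multiplicity one. The $N$ triples over it have the form $(x,x,y)$ with $\operatorname{len}(x,y)=4$. So the right side of (3.2) is at least $3N/4+N/12+N/6=N$.

*Step 2.* $r=2$, with multiplicities $\alpha\le\alpha'$. Then $\eta=0$ and $\chi=1/\alpha+1/\alpha'$. Lemma 2.4(2) excludes $\alpha=\alpha'=2$, since $1/N$ is not an integer. If $(\alpha,\alpha')=(2,3)$, then $n'\ge N$ for both subgroups, and (3.2) follows from $5/6=3/4+1/12$. Otherwise $\chi\le3/4$ and (3.3) holds.

*Step 3.* $r=3$. The subgroup is $\Gamma(2)$, so the multiplicities are pairwise coprime. As $\chi>0$, they are $2,3,5$. Then $\eta/N+\chi=1/15$ and (3.3) holds.

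This completes the proof of Theorem 2.6. ∎

## 4. Yetter–Drinfeld modules

Let $V$ be an elementary Yetter–Drinfeld module over $\Bbbk G$ with support $X$ and braiding $c$. Let $e=\dim V_x$ for $x\in X$, so that $D=de$. By Schur's lemma, $x$ acts on $V_x$ by a scalar $q$, which does not depend on $x$.

The third quantum symmetrizer is $(1+c_{23})T$, where
$$T=1+c_{12}+c_{12}c_{23}.$$
Its rank is at least $D\dim\mathfrak B_2(V)-\dim\ker T$. Hence
$$\varepsilon_3\le\dim\ker T-\frac{D^3-D}3.\tag{4.1}$$
As in [HLV1], $\mathfrak B(V)$ has *many cubic relations* if the right side of (4.1) is nonnegative.

### 4.1. Cocycles of the braid group

For $p=(x,y,z)$ let $M_p=V_x\otimes V_y\otimes V_z$. For an orbit $\mathcal O$ let $M=\bigoplus_{p\in\mathcal O}M_p$, and let $T_{\mathcal O}$ be the restriction of $T$ to $M$. We write $u_p$ for the component of $u\in M$ in $M_p$.

**Lemma 4.1** ([HLV1]). *If $Y$ is a plague of $\mathcal O$, then $\dim\ker T_{\mathcal O}\le e^3\,\#Y$.*

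*Proof.* The equation $Tu=0$ means that $u_{ap}+c_{12}u_{\sigma_2p}+c_{12}c_{23}u_p=0$ for all $p$. So a solution vanishing on $Y$ is zero. ∎

**Lemma 4.2.** *Let $\mathcal O$ be an orbit which is not split, and let $F$ be the number of fixed points of $\sigma_1$ in $\mathcal O$. Then $\dim\ker T_{\mathcal O}\le e^3(l+\eta)$. If $q\ne-1$, then $\dim\ker T_{\mathcal O}\le e^3(l+\eta)-eF/2$.*

*Proof.* Let $\sigma_1,\sigma_2$ act on $M$ by $-c_{12},-c_{23}$. Then
$$aT=(1+a+a^2)-(1+b).$$
A $1$-cocycle $f:\mathbb B_3\to M$ is given by any values $f(a),f(b)$ with $(1+a+a^2)f(a)=(1+b)f(b)$. Moreover, $f(\sigma_1)=0$ if and only if $f(a)=f(b)$. Hence $\ker T_{\mathcal O}$ is isomorphic to the space $Z$ of cocycles vanishing on $\sigma_1$.

Each $f\in Z$ defines an action of $\mathbb B_3$ on the disjoint union of the $M_p$ by
$$\xi*v=\xi v+f(\xi)_{\xi p}\qquad(v\in M_p).$$
By Lemma 2.4(3), $\Gamma$ is generated by meridians $m_i=\xi_i^{-1}\sigma_1^{L_i}\xi_i$, $1\le i\le s$, and elements $t_1,\dots,t_{\eta+1}$. Consider the linear map
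$$\Phi:Z\oplus M_o\to M_o^{\,\eta+1}\oplus\bigoplus_{i=1}^sM_{\xi_io},\qquad(f,v)\mapsto\big((t_j*v-v)_j,\ (\xi_i*v)_i\big).$$

Let $(f,v)\in\ker\Phi$. Since $f(\sigma_1)=0$, the equation $\xi_i*v=0$ implies that $m_i*v=v$. So $\Gamma$ fixes $v$, and $u_{\xi o}=\xi*v$ defines an element $u\in M$. It satisfies $f(\xi)=u-\xi u$ for all $\xi$. Thus $(f,v)\mapsto u$ is linear and injective on $\ker\Phi$. Moreover $\sigma_1u=u$, and $u$ vanishes on the cycles $C_i$ through the points $\xi_io$.

For a cycle $C$, let $\delta_C\le e^3$ be the dimension of the $\sigma_1$-invariants in $\bigoplus_{p\in C}M_p$. We have shown that
$$\dim Z+e^3\le(\eta+1+s)e^3+\sum_{C\notin\{C_1,\dots,C_s\}}\delta_C.$$
This gives the first claim.

If $q\ne-1$, then $1+c$ is nonzero on $V_x\otimes V_x$. So $\delta_C\le e^3-e$ for each cycle of length one. If such cycles exist, then $N\ge2$ by Lemma 2.3(3), and exactly $F/N$ of them are among the $C_i$. This gives the second claim. ∎

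### 4.2. Cubic relations

**Theorem 4.3.** *For every elementary Yetter–Drinfeld module,*
$$\varepsilon_3\le\dim\ker T-\frac{D^3-D}3\le\frac{de^3}{24}\,\big(6k_3+4k_4+m-K^2\big).$$
*The second inequality is strict if $q\ne-1$ and $K>2$.*

*Proof.* On $V_x\otimes V_x$ the braiding is $q$ times the flip. Choose a basis $v_1,\dots,v_e$ of $V_x$. Apply the arguments of Lemmas 2.5 and 4.1 to the tensors $v_i\otimes v_j\otimes v_k$ with $i,j,k$ not all equal. They show that the kernel of $T$ on the span of these tensors has dimension at most $(e^3-e)/3$. On $v_i\otimes v_i\otimes v_i$, the operator $T$ acts by $1+q+q^2$. So the orbits of size one contribute at most $d(e^3-e)/3$ to $\dim\ker T$ if $q=-1$, and at most $D$ more otherwise.

Every other orbit satisfies $\dim\ker T_{\mathcal O}\le e^3\omega(\mathcal O)$, by Lemma 2.5, Theorem 2.6 and Lemmas 4.1 and 4.2. For $q=-1$, the claim now follows from (2.5) and (4.1).

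Let $q\ne-1$. There are $dK$ triples $(x,x,y)$ with $xy\ne yx$. Their orbits are not split by Lemma 2.5, and so satisfy Theorem 2.6(1). By Lemma 4.2, our estimate improves by $edK/2=DK/2$. This is at least $D$, and it exceeds $D$ if $K>2$. ∎

The upper bound is $1$ for $\mathbb D_3$, it is $2$ for $\mathcal T,\mathcal A,\mathcal B$, and it is $0$ for the other racks of Table 1, when $e=1$. The table shows that $\varepsilon_3$ attains it for each of these racks.

For racks with $K=k_3$ we use the following part of the main theorem of [HLV1].

**Theorem 4.4** ([HLV1]). *Let $V$ be elementary with $K=k_3$. If $\mathfrak B(V)$ has many cubic relations, then $V$ appears in Table 1.*

**Theorem 4.5.** *Let $V$ be an elementary Yetter–Drinfeld module of dimension $D$ over an arbitrary field. The following are equivalent.*

1. *$\dim\mathfrak B_3(V)\le D\dim\mathfrak B_2(V)-(D^3-D)/3$.*
2. *$\mathfrak B(V)$ has many cubic relations.*
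3. *$V$ appears in Table 1.*
4. *The Hilbert series of $\mathfrak B(V)$ is a finite product of polynomials $(n)_{t^k}$ with $k\ne3$.*

*Proof.* By (4.1), (1) implies (2).

Assume (2). By Theorem 4.3 and Proposition 2.2, $X$ is one of the nine racks of Table 1. If $K=k_3$, then Theorem 4.4 gives (3). Otherwise $X$ is $\mathrm{Aff}(5,2)$ or $\mathrm{Aff}(5,3)$. Then $K=k_4=4$ and the bound in Theorem 4.3 is zero, so $q=-1$. The centralizer of $x_1$ is generated by $x_1$ [GHV, §5]. Hence $e=1$ and (3) holds.

The Hilbert series in Table 1 are given in [GHV, HLV1], so (3) implies (4). Finally, a factor $(n)_{t^k}=(1-t^{nk})/(1-t^k)$ with $k\ne3$ contributes $0$ or $1$ to $\varepsilon_3$. So (4) implies (1). ∎

**Corollary 4.6.** *For each real number $C\geq0$, only finitely many racks are supports of elementary modules with $\varepsilon_3\ge-C\dim V$.*

*Proof.* Theorem 4.3 gives $e^2K(K-7)\le24C$, so $K$ is bounded. By [HLV2, §2], $d\le K^2/2+1$. ∎

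## 5. Hilbert series

### 5.1. Graded Hopf algebras

The notation of this subsection is independent of Sections 2–4. Let $\Bbbk$ be algebraically closed, and let $A=\bigoplus_{n\ge0}A_n$ be a finite-dimensional graded Hopf algebra with $A_0$ semisimple. By the fundamental theorem of Hopf modules, $A$ is a graded free $A_0$-module on either side.

Choose orthogonal primitive idempotents $f_1,\dots,f_r\in A_0$, one for each simple module. The *graded Cartan matrix* $C(t)$ has entries $\sum_n\dim(f_iA_nf_j)\,t^n$, and $C(0)$ is the identity.

**Theorem 5.1.** *All complex zeros of $\det C(t)$ are roots of unity.*

For $\tau\in\Bbbk$, let $\theta_\tau$ be the algebra endomorphism of $A$ which is multiplication by $\tau^n$ on $A_n$. Let ${}_\tau A$ be the bimodule $A$ with left action twisted by $\theta_\tau$.

**Lemma 5.2.** *There is a finite set $\Sigma\subset\Bbbk$ such that for $\tau\notin\Sigma$ the Hochschild homology $HH_*(A,{}_\tau A)$ vanishes in all positive internal degrees.*

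*Proof.* A bimodule $M$ becomes a right module $M^{\rm ad}$ by $x\cdot y=S(y_{(2)})\,x\,y_{(1)}$. There is a standard isomorphism $HH_*(A,M)\simeq\operatorname{Tor}^A_*(M^{\rm ad},\Bbbk)$, see [FT]. Indeed, the two sides agree in homological degree zero, and the exact functor $M\mapsto M^{\rm ad}$ takes free bimodules to free modules.

The subspace $A_0\subseteq({}_\tau A)^{\rm ad}$ is an $A_0$-submodule $U$ which does not depend on $\tau$. Consider the graded $A$-linear map
$$\psi_\tau:U\otimes_{A_0}A\to({}_\tau A)^{\rm ad},\qquad x\otimes y\mapsto\theta_\tau(S(y_{(2)}))\,x\,y_{(1)}.$$
Both sides have dimension $\dim A$, and $\psi_\tau$ is polynomial in $\tau$. Since $\psi_0(\theta_0(y_{(2)})\otimes y_{(1)})=y$, the map $\psi_0$ is bijective. Hence $\psi_\tau$ is bijective outside a finite set $\Sigma$.

For $\tau\notin\Sigma$ we obtain $HH_*(A,{}_\tau A)\simeq\operatorname{Tor}^{A_0}_*(U,\Bbbk)$, which lies in internal degree zero. ∎

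Define integers $E_n$ by $\det C(t)=\prod_{n\ge1}(1-t^n)^{-E_n}$.

**Lemma 5.3.** *For each $n\ge1$, the rational function $\prod_{w\mid n}(1-\tau^w)^{E_w}\in\Bbbk(\tau)$ has neither zeros nor poles in $\Bbbk\setminus\Sigma$.*

*Proof.* Let $f=\sum f_i$ and write $fAf=I\oplus J$, where $I=\bigoplus\Bbbk f_i$ and $J$ is the part of positive degree. By Morita invariance and separability of $I$, we can compute $HH_*(A,{}_\tau A)$ from the normalized Hochschild complex of $fAf$ relative to $I$ [Lo, §1.2].

Choose homogeneous bases of the spaces $f_iJf_j$ and regard their elements as the arrows of a quiver. Let $W_j$ be the span of the closed paths $y_1\otimes\dots\otimes y_j$ of total degree $n$. It is zero unless $1\le j\le n$.

In internal degree $n$, the $j$-th term of the complex is $W_{j+1}\oplus(1\otimes W_j)$. The first summands form a subcomplex. The differential sends $1\otimes y$ to $(1-\lambda_j)y-1\otimes\partial y$, where $\partial$ is the bar differential and
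$$\lambda_j(y_1\otimes\dots\otimes y_j)=(-1)^{j-1}\tau^{\deg y_j}\,y_j\otimes y_1\otimes\dots\otimes y_{j-1}.$$
So the complex is the mapping cone of the chain map $1-\lambda$.

Now treat $\tau$ as a variable, and work over the localization of $\Bbbk[\tau]$ at a point $\tau_0\notin\Sigma$. The cone is exact by Lemma 5.2 and Nakayama's lemma. Each $1-\lambda_j$ is injective, since its determinant is a polynomial with constant term $1$. So the cokernels form an exact complex. The length of the $j$-th cokernel is the order of $\det(1-\lambda_j)$ at $\tau_0$. Consequently
$$Z_n(\tau)=\prod_j\det(1-\lambda_j)^{(-1)^{j-1}}$$
has order zero at $\tau_0$.

It remains to prove that
$$Z_n(\tau)=\prod_{w\mid n}(1-\tau^w)^{E_w}.\tag{5.1}$$
Expanding $\log\det C(t)=\operatorname{tr}\log C(t)$ gives
$$\det C(t)=\prod_\gamma\big(1-(-1)^{\ell(\gamma)}t^{\deg\gamma}\big).$$
Here $\gamma$ runs over the rotation classes of closed paths which are not proper powers, and $\ell(\gamma)$ is the length.

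We compare the contributions of one $\gamma$, of length $\ell$ and degree $w$, to the two sides of (5.1). Both are trivial unless $n=uw$ for an integer $u$. In that case put $j=u\ell$. On the span of the $\ell$ rotations of $\gamma^u$, the determinant of $1-\lambda_j$ is $1-(-1)^{(j-1)\ell}\tau^w$.

- If $\ell$ is even, then $\gamma$ contributes $(1-\tau^w)^{-1}$ to $Z_n$ and $-1$ to $E_w$.
- If $\ell$ is odd, then $\gamma$ contributes $1-\tau^w$ to $Z_n$ for odd $u$, and $(1+\tau^w)^{-1}=(1-\tau^w)/(1-\tau^{2w})$ for even $u$. It contributes $1$ to $E_w$ and $-1$ to $E_{2w}$.

The contributions agree in each case, which proves (5.1). ∎

*Proof of Theorem 5.1.* By Lemma 5.3 and induction on $n$, the function $(1-\tau^n)^{E_n}$ has neither zeros nor poles in $\Bbbk\setminus\Sigma$. So if $E_n\ne0$, then $\Sigma$ contains all $n$-th roots of unity in $\Bbbk$. In characteristic zero this forces $n\le\#\Sigma$, and the theorem follows.

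Let $\Bbbk$ have characteristic $p>0$, and put $L=p\cdot(\#\Sigma)!$. If $E_w\ne0$, then every prime divisor of $w$ divides $L$. Write $\det C(t)=\prod_i(1-\alpha_it)$ with $\alpha_i\in\mathbb C^\times$. Then $\sum_i\alpha_i^n=-\sum_{w\mid n}wE_w$, and therefore
$$\sum_i\alpha_i^{n(1+jL)}=\sum_i\alpha_i^n\qquad\text{for all }n\ge1,\ j\ge0.$$

Choose $n$ such that no quotient of two of the numbers $\beta_i=\alpha_i^n$ is a root of unity other than $1$. The sequence $\sum_i\beta_i(\beta_i^L)^j$ is constant in $j$. Geometric sequences with distinct ratios are linearly independent. So for each $\delta\ne1$, the sum of the $\beta_i$ with $\beta_i^L=\delta$ is zero. These $\beta_i$ are equal to each other and nonzero, so there are none. Hence $\alpha_i^{nL}=1$ for all $i$. ∎

### 5.2. Nichols algebras

**Theorem 5.4.** *Let $V$ be a Yetter–Drinfeld module over an arbitrary group $G$ and an arbitrary field $\Bbbk$. Assume that $\mathfrak B(V)$ is finite-dimensional.*

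1. *The Hilbert series of $\mathfrak B(V)$ is a product of cyclotomic polynomials. Thus almost all $\varepsilon_n$ vanish, and $\mathcal H_{\mathfrak B(V)}(t)=\prod_{n\ge2}(n)_t^{\varepsilon_n}$.*
2. *If $\Bbbk=\mathbb C$ and $G$ is finite, then for each $h\in G$ all zeros of $\sum_n\operatorname{tr}(h|\mathfrak B_n(V))\,t^n$ are roots of unity.*

*Proof.* (1) We first reduce to a finite group. We may assume that the support of $V$ generates $G$. Fix a homogeneous basis of $V$. Choose a finitely generated subring $R\subseteq\Bbbk$ containing the matrix entries of the elements of the support and of their inverses. Only finitely many quantum symmetrizers are nonzero. For each of them, adjoin to $R$ the inverse of a nonzero minor of the largest possible size.

Reduction modulo a maximal ideal of $R$ gives a Yetter–Drinfeld module over a finite field. The ranks of all symmetrizers are unchanged. Replacing $G$ by its finite image in the general linear group does not change the braiding. So we may assume that $G$ is finite and, after extending scalars, that $\Bbbk$ is algebraically closed.

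Let $A=(\mathfrak B(V)\#\Bbbk G)^*$. Then $A_0=\Bbbk^G$ is semisimple in every characteristic. Since $A$ is a graded free right $A_0$-module, each $Af_j$ has Hilbert series $\mathcal H_{\mathfrak B(V)}(t)$. Thus every column of $C(t)$ has this sum, and $\mathcal H_{\mathfrak B(V)}(t)$ divides $\det C(t)$.

By Theorem 5.1, the Hilbert series is a product of cyclotomic polynomials $\Phi_n$. Here $n\ge2$, as its value at $1$ is positive. By Möbius inversion, each such $\Phi_n$ is a product of integer powers of the $(k)_t$ with $k\mid n$.

(2) Take $A=\mathfrak B(V)\#\mathbb CG$, and let $S_1,\dots,S_r$ be the simple $G$-modules. Then $C_{ij}(t)$ is the graded multiplicity of $S_i$ in $\mathfrak B(V)\otimes S_j$. So $(\operatorname{tr}(h|S_i))_i$ is a left eigenvector of $C(t)$, and its eigenvalue is the graded trace of $h$. Theorem 5.1 gives the claim. ∎

**Corollary 5.5.** *Let $V$ be elementary and $\mathfrak B(V)$ finite-dimensional. Then the Hilbert series is, in a unique way, a finite product of integer powers of the $(n)_t$, $n\ge2$. The module $V$ appears in Table 1 if and only if the exponent of $(3)_t$ is nonnegative.*

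*Proof.* Combine Theorems 4.5 and 5.4. ∎

## References

[A+] N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher, L. Vendramin, *Higher Fomin–Kirillov algebras are infinite-dimensional*, arXiv:2610.10144.

[AHV] N. Andruskiewitsch, I. Heckenberger, L. Vendramin, *Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups*, arXiv:2411.02304.

[BZ] M. Boileau, H. Zieschang, *Heegaard genus of closed orientable Seifert 3-manifolds*, Invent. Math. 76 (1984).

[ETW] J. Ellenberg, T. Tran, C. Westerland, *Fox–Neuwirth–Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields*, arXiv:1701.04541.

[FT] P. Feng, B. Tsygan, *Hochschild and cyclic homology of quantum groups*, Comm. Math. Phys. 140 (1991).

[GHV] M. Graña, I. Heckenberger, L. Vendramin, *Nichols algebras of group type with many quadratic relations*, Adv. Math. 227 (2011); arXiv:1004.3723.

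[GVV] B. Greenfeld, L. Vendramin, S. Venkatesh, *Point modules of Nichols algebras over non-abelian groups*, arXiv:2608.03595.

[HLV1] I. Heckenberger, A. Lochmann, L. Vendramin, *Braided racks, Hurwitz actions and Nichols algebras with many cubic relations*, Transform. Groups 17 (2012); arXiv:1103.4526.

[HLV2] I. Heckenberger, A. Lochmann, L. Vendramin, *Nichols algebras with many cubic relations*, Trans. Amer. Math. Soc. 367 (2015); arXiv:1212.4330.

[Ig] K. Igusa, *Cyclic homology and the determinant of the Cartan matrix*, J. Pure Appl. Algebra 83 (1992).

[KS] M. Kapranov, V. Schechtman, *Shuffle algebras and perverse sheaves*, Pure Appl. Math. Q. 16 (2020).

[LL] S. Lentner, A. Lochmann, *Factorization of graded traces on Nichols algebras*, arXiv:1403.4287.

[Lo] J.-L. Loday, *Cyclic homology*, Springer, 1992.

[Re] N. ur Rehman, *Hurwitz orbits with a cellular automaton*, arXiv:1909.12137.

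[Sh] G. Shimura, *Introduction to the arithmetic theory of automorphic functions*, Princeton University Press, 1971.
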